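\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A characterization of the Harnack inequality]{A necessary and sufficient condition for the Harnack inequality for fully nonlinear integro-differential equations with unimodal kernels}
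\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which radially non-increasing kernels admit a scale invariant Harnack inequality. One explicit condition is necessary and sufficient, both for fully nonlinear equations with measurable coefficients and for isotropic unimodal L\'evy processes. We also prove a continuity estimate for all such kernels. It needs no scaling condition, and its constants do not depend on the kernel.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the regularity of solutions to
\begin{equation}\label{eq}
Iu(x):=\sup_{a\in\mathcal A}\inf_{b\in\mathcal B}\int_{\R^n}\delta(u,x,y)\kappa_{a,b}(x,y)\nu(|y|)\,dy=f(x),
\end{equation}
where $\delta(u,x,y):=u(x+y)+u(x-y)-2u(x)$ and $f$ is bounded. The coefficients are measurable and even in $y$, and satisfy
\[
0<\lambda\le\kappa_{a,b}(x,y)\le\Lambda .
\]
Nothing is assumed about their dependence on $x$. The profile $\nu:(0,\infty)\to[0,\infty)$ is \emph{unimodal}. By this we mean that it is non-increasing, not identically zero, and
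\[
\int_{\R^n}(1\wedge|y|^2)\nu(|y|)\,dy<\infty .
\]
Our goal is to find all profiles for which the scale invariant Harnack inequality holds.

For $\nu(r)=r^{-n-\sigma}$, nonlocal versions of the Krylov--Safonov theorem \cite{KS} are due to Bass and Levin \cite{BL}, Silvestre \cite{Sil}, and Caffarelli and Silvestre \cite{CS}. More general profiles were admitted in \cite{KKL,KL}. Kitano \cite{Kit} proved H\"older estimates and Harnack inequalities under the weak scaling condition \eqref{WS} below, which includes kernels of order two up to logarithms. All these results require the order to stay away from zero. For kernels of order zero, Kassmann and Mimica \cite{KM} found continuity estimates in an intrinsic scale, under scaling assumptions that keep the order away from two. See also \cite{BRSS} for the logarithmic Laplacian and \cite{KSS} for integrable kernels.

The question has also been studied for $\kappa_{a,b}\equiv1/2$, when $I$ generates an isotropic unimodal L\'evy process. Grzywny \cite{Grz} proved the Harnack inequality under weak scaling, with further assumptions if $n\le2$. Kim and Mimica \cite{KiMi} proved it for a class of subordinate Brownian motions which contains the geometric stable processes, so weak scaling is not necessary. Grzywny and Kwa\'snicki \cite{GK} gave other sufficient conditions and an example in which the inequality fails. Malmquist and Murugan \cite{MM} showed that it can fail even for subordinate Brownian motions. To our knowledge, no necessary and sufficient condition was known, even in this linear, translation invariant case.

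We give such a condition, and we show that it is the same for the L\'evy process and for the whole class of equations \eqref{eq}. We also remove all scaling assumptions from the continuity estimate.

\subsection{Assumptions and main results}

For $r>0$ set
\begin{gather*}
K(r):=\frac1{r^2}\int_{B_r}|y|^2\nu(|y|)\,dy,\qquad
h(r):=\int_{\R^n}\Big(1\wedge\frac{|y|^2}{r^2}\Big)\nu(|y|)\,dy,\\
\theta(r):=\frac{K(r)}{h(r)}\in(0,1].
\end{gather*}
Since $2\theta(r)=-rh'(r)/h(r)$, one may think of $2\theta(r)$ as the order of the equation at scale $r$. The weak scaling condition reads
\begin{equation}\label{WS}
h(tr)\le c_Ut^{-\alpha}h(r)\quad\text{for }r>0,\ t\ge1,\tag{WS}
\end{equation}
with some $c_U,\alpha>0$. It is equivalent to $\inf\theta>0$; see \cite[Section 2]{Kit}. Our condition restricts only the scales at which $\theta$ is small.

\begin{dfn}
Let $R_0\in(0,\infty]$. We say that (H) holds on $(0,R_0)$ if there is $N\ge2$ such that, for every $R\in(0,R_0)$ with $\theta(R)\le1/N$,
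\begin{align}
\nu(r)&\le N\nu(r+R)\quad\text{for all }r\ge R,\tag{H1}\label{H1}\\
R^n\nu(R)&\ge\theta(R)^Nh(R).\tag{H2}\label{H2}
\end{align}
\end{dfn}

When $\theta(R)$ is small, the associated process usually leaves a ball of radius $R$ by one long jump. Then \eqref{H1} says that nearby points jump to a given place at comparable rates. Condition \eqref{H2} says that a single jump of size $R$ is not too unlikely, compared with covering the same distance by many small jumps.

Solutions are bounded Borel functions on $\R^n$ which are continuous in the domain of the equation. Our first result holds for every unimodal profile.

\begin{thm}\label{thm:cont}
There are $\eta\in(0,1)$ and $C>0$, depending only on $n,\lambda,\Lambda$, such that every viscosity solution of \eqref{eq} in $B_R$ satisfies
\[
|u(x)-u(x')|\le C\Big(\frac{h(R)}{h(|x-x'|)}\Big)^{\eta}\Big(\sup_{\R^n}|u|+\frac{\sup_{B_R}|f|}{h(R)}\Big)
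\]
for all distinct $x,x'\in B_{R/2}$.
\end{thm}

The estimate is optimal up to the value of $\eta$. It follows that a scale invariant H\"older estimate holds if and only if \eqref{WS} holds; see Remark \ref{rem:sharp}. For the Harnack inequality the situation is different. First, positive order is needed only at the scale under consideration.

\begin{thm}\label{thm:one}
Let $\theta(R)\ge\epsilon>0$. If $u\ge0$ in $\R^n$ is a viscosity solution of \eqref{eq} in $B_{2R}$, then
\begin{equation}\label{HI}
\sup_{B_R}u\le C\Big(\inf_{B_R}u+\frac{\sup_{B_{2R}}|f|}{h(R)}\Big),
\end{equation}
where $C$ depends only on $n,\lambda,\Lambda,\epsilon$.
\end{thm}

Let $X$ be the L\'evy process with generator
\begin{equation}\label{gen}
Lu(x):=\frac{G}{2n}\Delta u(x)+\frac12\int_{\R^n}\delta(u,x,y)\nu(|y|)\,dy,\qquad G\ge0,
\end{equation}
and let $\tau_U$ be its exit time from $U$. A bounded Borel function $u$ is \emph{harmonic} in an open set $D$ if $u(x)=\E_xu(X_{\tau_U})$ for all open $U\Subset D$ and $x\in U$. We say that $X$ satisfies (EHI) on $(0,R_0)$ if there is $C_H$ such that $\sup_{B_R}u\le C_H\inf_{B_R}u$ whenever $R<R_0$ and $u\ge0$ is harmonic in $B_{2R}$. The main result of the paper is the following.

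\begin{thm}\label{thm:main}
Let $\nu$ be unimodal, $G=0$ and $R_0\in(0,\infty]$. The following are equivalent.
\begin{enumerate}
\item[(a)] Condition {\rm(H)} holds on $(0,R_0)$.
\item[(b)] For all $0<\lambda\le\Lambda$ there is $C$ such that \eqref{HI} holds for every $R<R_0$, every equation \eqref{eq}, and every viscosity solution in $B_{2R}$ which is non-negative in $\R^n$.
\item[(c)] The process $X$ satisfies {\rm(EHI)} on $(0,R_0)$.
\end{enumerate}
The constant in {\rm(b)} depends only on $n,\lambda,\Lambda,N$. Conversely, $N$ can be chosen to depend only on $n$ and $C_H$.
\end{thm}

For the linear problem a Gaussian part can be included, so that all isotropic unimodal L\'evy processes are covered. In that case we add $G/r^2$ to both $K(r)$ and $h(r)$, and we allow $\nu\equiv0$ if $G>0$.

\begin{thm}\label{thm:levy}
For any $G\ge0$, the process $X$ satisfies {\rm(EHI)} on $(0,R_0)$ if and only if {\rm(H)} holds on $(0,R_0)$.
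\end{thm}

We write $A\asymp B$ if $C^{-1}B\le A\le CB$ for some constant $C$. Condition (H) is preserved, with a larger $N$, when $\nu$ and $G$ are replaced by comparable quantities. This gives the following stability property. For diffusions, stability of the elliptic Harnack inequality is a theorem of Barlow and Murugan \cite{BM}.

\begin{cor}
If two isotropic unimodal L\'evy processes have $\nu\asymp\tilde\nu$ and $G\asymp\tilde G$, then one satisfies {\rm(EHI)} on $(0,R_0)$ if and only if the other does.
\end{cor}

\begin{rem}
In \cite{Kit} the profile itself may depend on $x$. Here the dependence on $x$ enters only through $\kappa_{a,b}$, so the results of \cite{Kit} on variable order are not contained in ours.
\end{rem}

\begin{rem}
We borrow several ideas. The bump function of Lemma \ref{lem:jump} goes back to \cite{Sil}, and the cones of Corollary \ref{cor:tail} come from \cite{Kit}. Lemma \ref{lem:abp} combines the sliding paraboloids of \cite{Cab,Sav} with the selection of a good scale from \cite{CS}. A Calder\'on--Zygmund decomposition stopped at a positive scale was used in \cite{ABP} for discrete equations. The intrinsic radii of Section \ref{sec:cont} are those of \cite{KM}, and the weighted maximum in Section \ref{sec:harnack} follows \cite{CS}.

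The new point in the sufficiency proof is that $\theta$ can pass from small to large values only at a scale where a single jump already averages the solution (Lemma \ref{lem:h}(5)). The new point in the necessity proof is that, when $\theta$ is small, the Harnack inequality itself allows us to discard all paths without a long jump.
\end{rem}

\subsection{Examples}

\begin{example}[Fractional Laplacian]
For $\nu(r)=r^{-n-\sigma}$ we have $\theta\equiv\sigma/2$ and $R^n\nu(R)/h(R)=(2-\sigma)\theta/|\partial B_1|$. Thus (H) holds on $(0,\infty)$ with $N=N(n)$. The constant in \eqref{HI} is therefore bounded on the whole range $0<\sigma<2$.
\end{example}

\begin{example}[Order zero]
Let $\nu(r)\asymp r^{-n}(\log(2/r))^\gamma$ for $0<r<1$, with $\gamma\ge-1$. Theorem \ref{thm:cont} gives the modulus of continuity $(\log(1/r))^{-\eta(\gamma+1)}$ if $\gamma>-1$, and $(\log\log(1/r))^{-\eta}$ if $\gamma=-1$. Here $K(R)\asymp R^n\nu(R)$ for $R<1$, so \eqref{H2} holds for large $N$. Moreover $\theta(R)\to0$ as $R\to0$. Hence the Harnack inequality holds on $(0,1)$ if and only if $\nu(r)\le C\nu(r+1)$ for all $r\ge1/2$. Polynomial and exponential tails are admissible, while Gaussian tails and compactly supported kernels are not.
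\end{example}

\begin{example}[A doubling kernel without the Harnack inequality]
Let $a_k=2^{k^2}$, $r_k=2^{-k^3}$ and
\[
\nu(r)=\sum_{k\ge1}a_kr_k^{-n}(1+r/r_k)^{-n-3}.
\]
Then \eqref{H1} holds at every scale. Fix $M\ge1$ and take $R=Mr_k(a_k/a_{k-1})^{1/2}$. As $k\to\infty$,
\[
K(R)\asymp M^{-2}a_{k-1},\qquad h(R)\asymp a_{k-1},\qquad R^n\nu(R)=o(a_{k-1}),
\]
with implicit constants independent of $M$. So \eqref{H2} fails for every $N$, and the Harnack inequality fails on every interval $(0,R_0)$. Compare the examples in \cite{MM}.
\end{example}

\section{Preliminaries}

\subsection{Notations}
The open ball of center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. For a cube $\Q$, the concentric cube with three times the side length is $3\Q$. We put $t^\pm=\max\{\pm t,0\}$ and
\begin{gather*}
T(r):=h(r)-K(r)=\int_{|y|\ge r}\nu(|y|)\,dy,\\
\Tail(u;x,r):=\frac1{h(r)}\int_{|y|\ge r}u(x+y)\nu(|y|)\,dy .
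\end{gather*}
Unless stated otherwise, constants depend only on $n,\lambda,\Lambda$. They never depend on $\nu$, except through parameters that are named. Until Section \ref{sec:nec} there is no Gaussian part.

\subsection{Viscosity solutions}
The extremal operators are
\[
\M^+u(x):=\int_{\R^n}\big(\Lambda\delta(u,x,y)^+-\lambda\delta(u,x,y)^-\big)\nu(|y|)\,dy
\]
and $\M^-u:=-\M^+(-u)$. Let $u$ be bounded and Borel on $\R^n$, and continuous in an open set $\Omega$. We write $\M^-u\le C_0$ in $\Omega$ if the following holds. Whenever a $C^2$ function $\varphi$ touches $u$ from below at $x\in\Omega$ in a closed ball around $x$, the function $v$ equal to $\varphi$ in that ball and to $u$ elsewhere satisfies $\M^-v(x)\le C_0$. Subsolutions, and solutions of \eqref{eq}, are defined in the same way.

We write $u\in S(C_0,\Omega)$ if $\M^-u\le C_0$ and $\M^+u\ge-C_0$ in $\Omega$, where $C_0\ge0$. A viscosity solution of \eqref{eq} in $\Omega$ belongs to $S(\sup_\Omega|f|,\Omega)$, and this is all we use about it.

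If $\M^-u\le C_0$ in $\Omega$ and a $C^2$ function touches $u$ from below at $x\in\Omega$, then the integral $\M^-u(x)$ converges absolutely and $\M^-u(x)\le C_0$. This follows by shrinking the ball and using monotone convergence, as in \cite[Lemma 3.3]{CS}. We use this fact, and its analogue for subsolutions, without comment. It implies that if $\M^-v\le C_0$ in $\Omega$ and $v\ge0$ within a fixed positive distance of $\Omega$, then
\begin{equation}\label{trunc}
\M^-v^+\le C_0+2\Lambda\sup_{x\in\Omega}\int_{\R^n}v^-(x+y)\nu(|y|)\,dy\quad\text{in }\Omega .
\end{equation}

\subsection{Translation and scale invariance}
Put $\tilde u(x)=u(x_0+Rx)$ and $\tilde\nu(r)=R^n\nu(Rr)/h(R)$. Then $\tilde\nu$ is unimodal, $\tilde h(r)=h(Rr)/h(R)$ and $\tilde\theta(r)=\theta(Rr)$. The extremal inequalities for $u$ become those for $\tilde u$ and $\tilde\nu$, with $C_0$ replaced by $C_0/h(R)$. Conditions \eqref{H1} and \eqref{H2} at scale $Rs$ become the same conditions at scale $s$.

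\subsection{Properties of $h$}

\begin{lem}\label{lem:h}
Let $0<r\le s$.
\begin{enumerate}
\item $K$ and $h$ are positive and continuous, $h$ is strictly decreasing, and $h(r)\le(s/r)^2h(s)$.
\item $(r/s)^{n+2}\theta(s)\le\theta(r)\le(s/r)^2\theta(s)$.
\item $r^n\nu(r)\le C(n)K(r)$.
\item There is $\epsilon_0=\epsilon_0(n)\in(0,1/2]$ such that $\theta(r)\le\epsilon_0$ implies $T(200r)\ge h(r)/2$.
\item If $\epsilon\le\epsilon_0$ and $\theta(r)<\epsilon\le\theta(2r)$, then $r^n\nu(r)\ge\epsilon h(r)/(4|B_2|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate from the definitions. The formula
\[
r^{-n}K(r)=\int_{B_1}|y|^2\nu(r|y|)\,dy
\]
gives (3) and shows that $r^{-n}K(r)$ is non-increasing. Since $r^2K(r)$ is non-decreasing, (2) follows from (1). Next, $T(200r)\ge h(r)-K(r)-|B_{200r}|\nu(r)$, so (4) follows from (3). In the situation of (5) we have $h(2r)\ge h(r)/2$ by (4). Therefore
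\[
\frac\epsilon2h(r)\le K(2r)\le\frac14K(r)+|B_2|r^n\nu(r)\le\frac\epsilon4h(r)+|B_2|r^n\nu(r).\qedhere
\]
\end{proof}

\section{Estimates by a single jump}

The estimates in this section hold at every scale, whatever the size of $\theta$.

\begin{lem}\label{lem:jump}
Let $u\ge0$ in $\R^n$ and $\M^-u\le C_0$ in $B_{2r}(x_0)$. Then
\[
\int_{\R^n}u(z)\nu(|z-x_0|+2r)\,dz\le C\Big(h(r)\inf_{B_r(x_0)}u+C_0\Big).
\]
\end{lem}

\begin{proof}
We may take $x_0=0$ and $r=1$. Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$, and let $t>\inf_{B_1}u$. The function $w=u-t\zeta$ has a negative global minimum at some $x\in B_2$. For all $z$ we have $w(z)-w(x)\ge(u(z)-t)^+$. Hence
\[
C_0\ge\M^-w(x)+t\M^-\zeta(x)\ge2\lambda\int_{\R^n}(u(z)-t)^+\nu(|z-x|)\,dz-Cth(1).
\]
Now use $|z-x|\le|z|+2$ and
\[
\int_{\R^n}\nu(|z|+2)\,dz\le|B_1|\nu(1)+T(1)\le Ch(1),
\]
and let $t$ decrease to $\inf_{B_1}u$.
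\end{proof}

\begin{cor}\label{cor:tail}
Let $u\ge0$ in $\R^n$ and $\M^-u\le C_0$ in $B_r(x_0)$. If $|\{u>t\}\cap B_r(x_0)|<|B_{r/8}|$, then
\[
\Tail(u;x_0,r)\le C\big(t+C_0/h(r)\big).
\]
\end{cor}

\begin{proof}
Take $x_0=0$. Cover $\R^n$ by a number $C(n)$ of cones $V_i=\{y:y\cdot\xi_i\ge\frac9{10}|y|\}$, where $|\xi_i|=1$, and put $x_i=r\xi_i/2$. For $y\in V_i$ with $|y|\ge r$,
\[
|y-x_i|^2\le|y|^2-\tfrac{13}{20}r|y|\le(|y|-r/4)^2 .
\]
So $\nu(|y|)\le\nu(|y-x_i|+r/4)$. By hypothesis, $\inf_{B_{r/8}(x_i)}u\le t$. Apply Lemma \ref{lem:jump} with center $x_i$ and radius $r/8$, use $h(r/8)\le64h(r)$, and sum over $i$.
\end{proof}

\begin{lem}\label{lem:up}
Let $u\ge0$ in $\R^n$ and $\M^+u\ge-C_0$ in a neighborhood of $\ol B_{2r}(x_0)$. Then
\[
(1-\theta(r))u(x_0)\le\frac\Lambda\lambda\Big(\theta(r)\sup_{\ol B_{2r}(x_0)}u+\sup_{x\in\ol B_r(x_0)}\Tail(u;x,r)\Big)+\frac{C_0}{2\lambda h(r)}.
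\]
\end{lem}

\begin{proof}
Let $U=\sup_{\ol B_{2r}(x_0)}u$, which we may assume to be positive. Let $x$ maximize $u(x)-U|x-x_0|^2/r^2$ on $\ol B_{2r}(x_0)$. Then $|x-x_0|\le r$ and $u(x)\ge u(x_0)$. For $|y|<r$ we have $\delta(u,x,y)\le2U|y|^2/r^2$. For $|y|\ge r$ we use
\[
\Lambda\delta(u,x,y)^+-\lambda\delta(u,x,y)^-\le\Lambda\big(u(x+y)+u(x-y)\big)-2\lambda u(x).
\]
This gives
\[
-C_0\le2\Lambda UK(r)+2\Lambda h(r)\Tail(u;x,r)-2\lambda T(r)u(x_0).
\]
Divide by $2\lambda h(r)$.
\end{proof}

\section{An estimate of Alexandroff--Bakelman--Pucci type}

\begin{lem}\label{lem:abp}
For $\epsilon>0$ there are $M_1\ge1$ and $\mu_1>0$, depending only on $n,\lambda,\Lambda,\epsilon$, with the following property. Let $\theta(r)\ge\epsilon$ and $t>0$. Suppose $u\ge0$ in $\R^n$, $\M^-u\le th(r)$ in $B_{4r}(x_0)$, and $u(x_0)\le t$. Then
\[
|\{u\le M_1t\}\cap B_{4r}(x_0)|\ge\mu_1r^n .
\]
\end{lem}

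\begin{proof}
We may take $x_0=0$ and $r=t=1$. For $z\in B_1$, the function $u(\cdot)+|\cdot-z|^2$ has a global minimum $m_z<2$ at some point $x=x(z)\in B_{5/2}$. Put
\[
w(y):=u(x+y)+|x+y-z|^2-m_z\ge0 .
\]
For $|y|<1$ we use $\delta(u,x,y)=w(y)+w(-y)-2|y|^2$. For $|y|\ge1$ we use $\delta(u,x,y)\ge-2u(x)\ge-4$. The equation at $x$ gives
\[
2\lambda\int_{B_1}w(y)\nu(|y|)\,dy\le(1+4\Lambda)h(1)\le\frac{1+4\Lambda}{\epsilon}\int_{B_1}|y|^2\nu(|y|)\,dy .
\]
The superlevel sets of $\nu(|y|)$ in $B_1$ are balls, up to null sets. By the layer cake formula there is therefore a radius $s=s(z)\in(0,1]$ such that
\begin{equation}\label{good}
\int_{B_s}w\,dy\le A_1s^2|B_s|,\qquad A_1:=\frac{1+4\Lambda}{2\lambda\epsilon}.
\end{equation}
We draw two conclusions from \eqref{good}.

First, $w\le2\cdot10^nA_1$ on at least half of $B_{s/10}$. Since $u(x+y)\le w(y)+2$, we get
\begin{equation}\label{half}
|\{u\le M_1\}\cap B_{s/10}(x)|\ge\tfrac12|B_{s/10}|,\qquad M_1:=2\cdot10^nA_1+2 .
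\end{equation}

Second, we claim that
\begin{equation}\label{vertex}
z'\in B_1\ \text{ and }\ |x(z')-x|\le s/2\quad\Longrightarrow\quad|z'-z|\le4\cdot8^nA_1s .
\end{equation}
Let $z'\ne z$, $x'=x(z')$ and $e=(z'-z)/|z'-z|$. The affine function
\[
\ell(\xi):=\big(m_{z'}-|\xi-z'|^2\big)-\big(m_z-|\xi-z|^2\big)
\]
has gradient $2(z'-z)$. It satisfies $\ell(\xi)\le w(\xi-x)$ for all $\xi$, and $\ell(x')=w(x'-x)\ge0$. Hence $w(\xi-x)\ge|z'-z|s/4$ on the ball $B_{s/8}(x'+se/4)$, which lies in $B_s(x)$. Now \eqref{vertex} follows from \eqref{good}.

By Vitali's covering lemma there are countably many $z_i$, with $x_i=x(z_i)$ and $s_i=s(z_i)$, such that the balls $B_{s_i/10}(x_i)$ are disjoint and the balls $B_{s_i/2}(x_i)$ contain all the points $x(z)$. By \eqref{vertex}, the closed balls of center $z_i$ and radius $4\cdot8^nA_1s_i$ cover $B_1$. Using \eqref{half}, we conclude that
\[
|B_1|\le C\sum_is_i^n\le C|\{u\le M_1\}\cap B_4| .\qedhere
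\]
\end{proof}

\section{Barrier function}

\begin{lem}\label{lem:bar}
For $\epsilon>0$ there is $p=p(n,\lambda,\Lambda,\epsilon)\ge4$ such that, if $\theta(1)\ge\epsilon$, the function $\Phi(x)=e^{-p|x|^2}$ satisfies
\[
\M^-\Phi(x)\ge h(1)\Phi(x)\quad\text{for }|x|\ge1 .
\]
\end{lem}

\begin{proof}
We have
\[
\frac{\delta(\Phi,x,y)}{2\Phi(x)}=e^{-p|y|^2}\cosh(2p\,x\cdot y)-1\ge-\min\{1,p|y|^2\}.
\]
Suppose in addition that $|y|\le1/4$ and $|x\cdot y|\ge|x||y|/2$, and put $t=p|y|$. Then
\[
\log\cosh(2p\,x\cdot y)\ge\log\cosh t\ge\tfrac25\min\{t,t^2\},\qquad p|y|^2\le\tfrac14\min\{t,t^2\}.
\]
So the quotient above is at least $\exp(\frac3{20}\min\{t,t^2\})-1\ge t^2/100$. The condition $|x\cdot y|\ge|x||y|/2$ holds on a fixed fraction of each sphere. Therefore
\[
\frac{\M^-\Phi(x)}{\Phi(x)}\ge\big(c(n)\lambda p^2-2\Lambda p\big)\int_{B_{1/4}}|y|^2\nu(|y|)\,dy-2\Lambda T(1/4).
\]
The integral is at least $4^{-n-2}K(1)\ge4^{-n-2}\epsilon h(1)$, and $T(1/4)\le16h(1)$. It remains to take $p$ large.
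\end{proof}

\begin{cor}\label{cor:dbl}
Let $\theta(r)\ge\epsilon$ and $M\ge1$. If $u\ge0$ in $\R^n$ and $\M^-u\le C_0$ in $B_{2Mr}$, then
\[
\inf_{B_r}u\le C\Big(\inf_{B_{Mr}}u+\frac{C_0}{h(r)}\Big),\qquad C=C(n,\lambda,\Lambda,\epsilon,M).
\]
\end{cor}

\begin{proof}
Take $r=1$, and put $t=\inf_{B_1}u$ and $c=e^{-pM^2}$. We may suppose that $\inf_{B_M}u<ct/2$. Then $w=u-t\Phi$ takes a value below $-ct/2$ in $B_M$. On the other hand, $w\ge0$ on $\ol B_1$ and $w\ge-ct/4$ outside $B_{3M/2}$. So $w$ attains its global minimum at a point $x$ with $1<|x|<3M/2$, and there $\Phi(x)\ge c/2$. Hence
\[
C_0\ge\M^-u(x)\ge t\M^-\Phi(x)\ge cth(1)/2 .\qedhere
\]
\end{proof}

\section{Point to measure estimate}

\begin{lem}\label{lem:cube}
For $\epsilon>0$ there are $M_2>1$ and $\mu_2\in(0,1)$, depending only on $n,\lambda,\Lambda,\epsilon$, with the following property. Let $\Q$ be a cube of center $x_0$ and side $l$, where $\theta(l)\ge\epsilon$, and let $t>0$. Suppose $u\ge0$ in $\R^n$, $\M^-u\le th(l)$ in $B_{4\sqrt nl}(x_0)$, and $\inf_{3\Q}u\le t$. Then
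\[
|\{u\le M_2t\}\cap\Q|\ge\mu_2|\Q| .
\]
\end{lem}

\begin{proof}
Let $r=l/10$. Then $\theta(r)\ge10^{-n-2}\epsilon$ and $h(l)\le h(r)$. Corollary \ref{cor:dbl} with $M=20\sqrt n$ gives a point $x_1\in B_r(x_0)$ with $u(x_1)\le Ct$. Apply Lemma \ref{lem:abp} in $B_{4r}(x_1)\subset\Q$.
\end{proof}

The usual iteration of this lemma needs a lower bound for $\theta$ at all small scales. We show that a bound at the top scale is enough.

\begin{thm}\label{thm:weak}
For $\epsilon>0$ there are $\rho\in(0,1]$ and $C$, depending only on $n,\lambda,\Lambda,\epsilon$, with the following property. If $\theta(R)\ge\epsilon$, $u\ge0$ in $\R^n$, and $\M^-u\le C_0$ in $B_{10nR}$, then
\[
\Big(\frac1{|B_R|}\int_{B_R}u^\rho\,dx\Big)^{1/\rho}\le C\Big(\inf_{B_R}u+\frac{C_0}{h(R)}\Big).
\]
\end{thm}

\begin{proof}
Take $R=1/2$, and let $\Q_0$ be the unit cube centered at the origin. Then $\theta(1)\ge\epsilon':=\min\{\epsilon/4,\epsilon_0\}$ and $h(1)\ge h(R)/4$. It suffices to prove $\int_{\Q_0}u^\rho\,dx\le C$ under the assumptions $\inf_{\Q_0}u\le1$ and $C_0\le h(1)$.

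We first define a length $l_*\ge0$ and a function $\bar u\le u$ on $\Q_0$. If $\theta(2^{-k})\ge\epsilon'$ for all $k\ge0$, put $l_*=0$ and $\bar u=u$. Otherwise let $r=2^{-k}$, where $k$ is the first index with $\theta(2^{-k})<\epsilon'$. Lemma \ref{lem:h}(5) gives
\begin{equation}\label{trans}
r^n\nu(r)\ge c\,h(r),\qquad c=c(n,\epsilon)>0 .
\end{equation}
Let $l_*$ be the largest dyadic number not exceeding $r/(3\sqrt n)$. On each dyadic subcube $\Q$ of $\Q_0$ with side $l_*$, put $\bar u=\inf_\Q u$. Lemma \ref{lem:jump}, applied at the center of $\Q$ with radius $r/3$, gives
\[
\nu(r)\int_\Q u\,dx\le Ch(r)\Big(\inf_\Q u+1\Big).
\]
By \eqref{trans}, the mean of $u$ on $\Q$ is at most $C(\bar u+1)$. Jensen's inequality now shows that
\begin{equation}\label{jensen}
\int_{\Q_0}u^\rho\,dx\le C\int_{\Q_0}(\bar u+1)^\rho\,dx\quad\text{for all }\rho\in(0,1].
\end{equation}
This is trivially true also when $l_*=0$.

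In both cases, Lemma \ref{lem:h}(2) gives $\theta(l)\ge\epsilon''(n,\epsilon)>0$ for all dyadic $l\in[l_*,1]$. Let $M_2,\mu_2$ be the constants of Lemma \ref{lem:cube} for $\epsilon''$. For $t\ge1$ put
\[
E=\{\bar u>M_2t\}\cap\Q_0,\qquad F=\{\bar u>t\}\cap\Q_0 .
\]
Lemma \ref{lem:cube} applied to $\Q_0$ gives $|E|\le1-\mu_2$. Let $\Q$ be a proper dyadic subcube with $|E\cap\Q|>(1-\mu_2)|\Q|$, and let $\tilde\Q$ be its predecessor. We claim that $\tilde\Q\subset F$. If the side of $\Q$ is at least $l_*$, then $\inf_{3\Q}u>t$ by Lemma \ref{lem:cube}, so $\bar u>t$ on $\tilde\Q$. If the side is smaller than $l_*$, then $\bar u$ is constant on $\tilde\Q$, and the claim is clear.

The Calder\'on--Zygmund lemma \cite[Lemma 4.2]{CC} states that these two properties of sets $E\subset F\subset\Q_0$ imply $|E|\le(1-\mu_2)|F|$. By iteration,
\[
|\{\bar u>M_2^k\}\cap\Q_0|\le(1-\mu_2)^k\quad\text{for }k\ge1 .
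\]
Choose $\rho\in(0,1]$ with $M_2^\rho(1-\mu_2)<1$ and use \eqref{jensen}.
\end{proof}

\section{Continuity estimate}\label{sec:cont}

Set $A:=(20n)^2$. The next lemma has the same form whether or not $\theta$ is small.

\begin{lem}\label{lem:growth}
There is $c_1=c_1(n,\lambda,\Lambda)\in(0,1)$ with the following property. If $h(r)=Ah(s)$, there is a probability measure $\pi$ on $B_s$, depending only on $\nu,r,s$, such that
\[
\inf_{B_r}v+\frac{C_0}{h(r)}\ge c_1
\]
whenever $v\ge0$ in $\R^n$, $\M^-v\le C_0$ in $B_{s/2}$, and $\pi(\{v\ge1\})\ge1/2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:h}(1) we have $s\ge20nr$. If $\theta(r)\ge\epsilon_0$, let $\pi$ be the uniform measure on $B_r$ and use Theorem \ref{thm:weak}. If $\theta(r)<\epsilon_0$, let $\pi$ be proportional to $\nu(|z|+2r)\,dz$ on $B_s$. By Lemma \ref{lem:h}(4),
\begin{align*}
\int_{B_s}\nu(|z|+2r)\,dz&\ge\int_{B_s\setminus B_{2r}}\nu(2|z|)\,dz\\
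&=2^{-n}\big(T(4r)-T(2s)\big)\ge2^{-n-2}h(r),
\end{align*}
and the conclusion follows from Lemma \ref{lem:jump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Choose $\eta\in(0,1)$ and $\epsilon_2>0$ so small that
\begin{equation}\label{eta}
2\epsilon_2+16\Lambda\sum_{i\ge1}(A^{\eta i}-1)A^{1-i}\le\frac{c_1}2,\qquad1-\frac{c_1}4\le A^{-\eta}.
\end{equation}
Translate $x'$ to the origin and put $s_0=R/2$, so that $u\in S(C_0,B_{s_0})$ with $C_0=\sup|f|$. After dividing $u$ by a constant, we may assume $|u|\le1/2$ in $\R^n$ and $C_0\le\epsilon_2h(s_0)$. Define $s_k$ by $h(s_k)=A^kh(s_0)$ for all $k$ such that $A^kh(s_0)<h(0+)$.

We construct a non-decreasing sequence $\alpha_k$ and a non-increasing sequence $\beta_k$ with
\begin{equation}\label{osc}
\alpha_k\le u\le\beta_k\ \text{ in }B_{s_k},\qquad\beta_k-\alpha_k=A^{-\eta k}.
\end{equation}
Take $\alpha_0=-1/2$ and $\beta_0=1/2$; these bounds hold in all of $\R^n$. Suppose that \eqref{osc} holds up to $k$ and that $s_{k+1}$ is defined. Let $\pi$ be the measure of Lemma \ref{lem:growth} for $r=s_{k+1}$ and $s=s_k$. Replacing $u$ by $-u$ if necessary, we may assume that
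\[
v:=2A^{\eta k}(u-\alpha_k)
\]
satisfies $\pi(\{v\ge1\})\ge1/2$.

We have $v\ge0$ in $B_{s_k}$. For $1\le i\le k$, the induction hypothesis gives $v\ge-2(A^{\eta i}-1)$ in $B_{s_{k-i}}$, and for $i=k$ this holds in $\R^n$. If $x\in B_{s_k/2}$ and $x+y\notin B_{s_{k-i+1}}$, then $|y|\ge s_{k-i+1}/2$. Moreover
\[
T(s_{k-i+1}/2)\le4A^{1-i}h(s_k),\qquad2A^{\eta k}C_0\le2\epsilon_2h(s_k).
\]
By \eqref{trunc} and \eqref{eta}, it follows that $\M^-v^+\le c_1h(s_k)/2$ in $B_{s_k/2}$. Lemma \ref{lem:growth} yields $v\ge c_1/2$ in $B_{s_{k+1}}$. By \eqref{eta}, we obtain \eqref{osc} for $k+1$ with $\beta_{k+1}=\beta_k$ and $\alpha_{k+1}=\beta_k-A^{-\eta(k+1)}$.

If $0<|x|<s_0$, choose $k$ with $A^kh(s_0)<h(|x|)\le A^{k+1}h(s_0)$. Then $x\in B_{s_k}$, and
\[
|u(x)-u(0)|\le A^{-\eta k}\le\big(4Ah(R)/h(|x|)\big)^\eta .
\]
If $|x|\ge s_0$, the estimate is trivial because $h(R)/h(|x|)\ge1/4$.
\end{proof}

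\begin{rem}\label{rem:sharp}
Let $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1=\varphi(0)$, and let $r<R/2$. The function $u=\varphi(\cdot/r)$ solves an equation \eqref{eq} with $|f|\le Ch(r)$, and $u(0)-u(re_1)=1$. So the factor $(h(R)/h(r))^\eta$ in Theorem \ref{thm:cont} cannot be replaced by anything smaller than $c\,h(R)/h(r)$. In particular, an estimate with the factor $(r/R)^\alpha$ for all $r<R$ implies \eqref{WS}. Conversely, under \eqref{WS} the theorem gives the factor $(r/R)^{\alpha\eta}$.
\end{rem}

\section{Harnack inequality}\label{sec:harnack}

Set $\epsilon_1:=\lambda/(8\Lambda)$. We first show that bounds which lose a power of the scale can be improved to a pointwise bound.

\begin{lem}\label{lem:sup}
Let $u\in S(C_0,B_2)$ be non-negative in $\R^n$. Let $\rho\in(0,1]$, $q\ge0$ and $m>C_0/h(1)$. Suppose that for every $r\in(0,1)$ at least one of the following holds:
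\begin{enumerate}
\item[(i)] $\big(\int_{B_1}u^\rho\,dx\big)^{1/\rho}\le r^{-q}m$;
\item[(ii)] $\theta(r)\le\epsilon_1$, and $\Tail(u;x,r)\le r^{-q}m$ for all $x\in B_1$.
\end{enumerate}
Then $\sup_{B_{1/2}}u\le Cm$, where $C=C(n,\lambda,\Lambda,\rho,q)$.
\end{lem}

\begin{proof}
Put $\beta=q+n/\rho$. In both cases we have
\begin{equation}\label{tails}
\Tail(u;x,r)\le Cr^{-\beta}m\quad\text{whenever }B_r(x)\subset B_1 .
\end{equation}
Indeed, under (i), Chebyshev's inequality gives $|\{u>Cr^{-\beta}m\}\cap B_1|<|B_{r/8}|$, and Corollary \ref{cor:tail} applies.

Let $M_1,\mu_1$ be the constants of Lemma \ref{lem:abp} for $\epsilon=\epsilon_1$, and put $\gamma=1/(4M_1)$. Fix $\tau\in(0,1/16)$ with $(1-8\tau)^{-\beta}\le1+\gamma$. Let $x_0$ maximize $(1-|x|)^\beta u(x)$ on $\ol B_1$; we may assume that the maximum is positive. Put $U=u(x_0)$ and $r=\tau(1-|x_0|)$. Then
\[
B_{8r}(x_0)\subset B_1\qquad\text{and}\qquad u\le(1+\gamma)U\le2U\ \text{ in }B_{8r}(x_0).
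\]
It suffices to prove $U\le Cr^{-\beta}m$, because then
\[
\sup_{B_{1/2}}u\le2^\beta(1-|x_0|)^\beta U\le Cm .
\]

If $\theta(r)\le\epsilon_1$, then Lemma \ref{lem:up} and \eqref{tails} give $\frac78U\le\frac14U+Cr^{-\beta}m$, as required.

If $\theta(r)>\epsilon_1$, then (i) holds for this $r$. Let $v=((1+\gamma)U-u)^+$. The negative part of $(1+\gamma)U-u$ is at most $u$ and vanishes in $B_{8r}(x_0)$. So \eqref{trunc} and \eqref{tails} give
\[
\M^-v\le C_2r^{-\beta}m\,h(r)\quad\text{in }B_{4r}(x_0)
\]
for some constant $C_2$. If $C_2r^{-\beta}m>\gamma U$, we are done. Otherwise, since $v(x_0)=\gamma U$, Lemma \ref{lem:abp} applies with $t=\gamma U$. It gives $v\le U/4$, and hence $u\ge U/2$, on a subset of $B_1$ of measure at least $\mu_1r^n$. By (i),
\[
\mu_1r^n(U/2)^\rho\le(r^{-q}m)^\rho ,
\]
which is again the required bound.
\end{proof}

\begin{prop}\label{prop:harnack}
Let $u\in S(C_0,B_{10nR})$ be non-negative in $\R^n$. Assume one of the following:
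\begin{enumerate}
\item[(1)] $\theta(R)\ge\epsilon$;
\item[(2)] $\theta(R)\le1/N$, and \eqref{H1}, \eqref{H2} hold at every scale $s\le R$ such that $\theta\le1/N$ on $[s,R]$.
\end{enumerate}
Then
\[
\sup_{B_{R/2}}u\le C\Big(\inf_{B_R}u+\frac{C_0}{h(R)}\Big),
\]
where $C$ depends only on $n,\lambda,\Lambda$, and on $\epsilon$ or $N$ respectively.
\end{prop}

\begin{proof}
Take $R=1$, and let $m>\inf_{B_1}u+C_0/h(1)$. In case (1), Theorem \ref{thm:weak} gives condition (i) of Lemma \ref{lem:sup} for all $r$, with $q=0$ and with $Cm$ in place of $m$.

Consider case (2). By Lemma \ref{lem:jump},
\begin{equation}\label{W}
\int_{\R^n}u(z)\nu(|z|+2)\,dz\le Ch(1)m .
\end{equation}
By \eqref{H1} and \eqref{H2} at scale $1$, we have $\nu(3)\ge N^{-2}\nu(1)\ge N^{-2}\theta(1)^Nh(1)$. Hence
\begin{equation}\label{L1}
\int_{B_1}u\,dx\le C\theta(1)^{-N}m .
\end{equation}
Put $\epsilon_3=\min\{\epsilon_1,1/N\}$ and fix $r\in(0,1)$.

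Suppose that $\theta(s)>\epsilon_3$ for some $s\in[r,1]$. Then $\theta(1)\ge\epsilon_3r^2$ by Lemma \ref{lem:h}(2). So \eqref{L1} gives $\int_{B_1}u\,dx\le Cr^{-2N}m$.

Suppose instead that $\theta\le\epsilon_3$ on $[r,1]$. Then \eqref{H1} gives $\nu(s)\le N\nu(2s)$ for $s\in[r,1]$. Consequently
\[
\nu(s)\le Nr^{-\log_2N}\nu(1)\le Nr^{-N}\nu(1)\quad\text{for }s\in[r,1].
\]
Using also \eqref{H1} at scale $1$, we find for $x\in B_1$ and $|y|\ge r$ that
\[
\nu(|y|)\le N^4r^{-N}\nu(|y|+3)\le N^4r^{-N}\nu(|x+y|+2).
\]
Since $h(r)\ge h(1)$, \eqref{W} gives $\Tail(u;x,r)\le Cr^{-N}m$.

Thus Lemma \ref{lem:sup} applies with $\rho=1$, $q=2N$ and $Cm$ in place of $m$. In both cases, let $m$ decrease to $\inf_{B_1}u+C_0/h(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one} and of {\rm(a)}$\Rightarrow${\rm(b)} in Theorem \ref{thm:main}]
Put $r=R/(10n)$. Under the hypothesis of Theorem \ref{thm:one} we have $\theta(r)\ge(10n)^{-n-2}\epsilon$. Under (H), either case (1) with $\epsilon=1/N$ or case (2) of Proposition \ref{prop:harnack} holds at scale $r$. Since $h(r)\ge h(R)$, we obtain
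\[
\sup_{B_{r/2}(x)}u\le C\Big(\inf_{B_{r/2}(x)}u+\frac{\sup_{B_{2R}}|f|}{h(R)}\Big)\quad\text{for all }x\in B_R .
\]
Any two points of $B_R$ are joined by a chain of at most $C(n)$ such balls, and \eqref{HI} follows.
\end{proof}

\section{L\'evy processes and the necessity of (H)}\label{sec:nec}

Now let $X$ have the generator \eqref{gen} with $G\ge0$, and include $G/r^2$ in $K$ and $h$. We use Dynkin's formula and two other standard facts. Let $D$ be a bounded open set and $x\in D$. A jump longer than $\diam D$ leaves $D$, so
\begin{equation}\label{exit}
\E_x\tau_D\le1/T(\diam D).
\end{equation}
For a Borel set $E$ at positive distance from $D$, the Ikeda--Watanabe formula \cite{IW} states that
\[
\Prob_x(X_{\tau_D}\in E)=\E_x\int_0^{\tau_D}\int_E\nu(|z-X_t|)\,dz\,dt .
\]
In particular,
\begin{equation}\label{IWb}
\Prob_x(X_{\tau_D}\in E)\le|E|\,\nu(\dist(E,D))\,\E_x\tau_D .
\end{equation}

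\subsection{Harmonic functions}
For $\ell>0$ let $\nu_\ell=\nu+c_\ell\chi_{(0,\ell)}$, where $c_\ell\int_{B_\ell}|y|^2dy=G$. Let $L_\ell$ be the operator \eqref{gen} with profile $\nu_\ell$ and no Gaussian part. The profile $\nu_\ell$ is unimodal. At scales $r\ge\ell$, the functions $\nu,K,h$ for $L_\ell$ coincide with those for $L$. In particular, Lemma \ref{lem:h} holds for $L$. If $G=0$, then $L_\ell=L$.

\begin{lem}\label{lem:harm}
Let $u$ be harmonic in $D$, and let $u_\varrho$ be its mollification at scale $\varrho$. Then $u$ is continuous in $D$. Moreover, for fixed $\varrho$, we have $L_\ell u_\varrho\to0$ uniformly on $D_\varrho:=\{x:\dist(x,\R^n\setminus D)>\varrho\}$ as $\ell\to0$.
\end{lem}

\begin{proof}
For $x\in U\Subset D$, the Markov property gives
\[
|u(x)-\E_xu(X_t)|\le2\sup|u|\;\Prob_x(\tau_U\le t).
\]
The right side tends to $0$ as $t\to0$, locally uniformly in $U$. If $G>0$ or $T(0+)=\infty$, then $X_t$ has a density; for the second case see \cite[Theorem 27.7]{Sato}. So $\E_xu(X_t)$ is continuous in $x$, and hence so is $u$. In the remaining case $X$ is a compound Poisson process. Letting $U$ shrink to $x$, we get
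\[
u(x)=T(0+)^{-1}\int_{\R^n}u(x+y)\nu(|y|)\,dy ,
\]
which is again continuous.

By translation invariance, $u_\varrho$ is harmonic in $D_\varrho$. It has bounded derivatives of all orders, so Dynkin's formula gives $Lu_\varrho=0$ in $D_\varrho$. Finally, $L_\ell u_\varrho\to Lu_\varrho$ uniformly, by Taylor's formula.
\end{proof}

We can now apply the earlier results to $u_\varrho$ and $\nu_\ell$, and let first $\ell\to0$ and then $\varrho\to0$. This has two consequences.

First, Lemmas \ref{lem:jump} and \ref{lem:up} hold for non-negative harmonic functions, with $\lambda=\Lambda=1/2$ and $C_0=0$, whenever $\ol B_{2r}(x_0)\subset D$. To pass to the limit, note that $\Tail(u_\varrho;\cdot,r)$ is the mollification of the continuous function $\Tail(u;\cdot,r)$. In the same way, the barrier of Lemma \ref{lem:bar} satisfies $L\Phi\ge0$ for $|x|\ge1$.

Second, we obtain the sufficiency statements for $X$.

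\begin{proof}[Proof of {\rm(b)}$\Rightarrow${\rm(c)} in Theorem \ref{thm:main}, and of {\rm(H)}$\Rightarrow${\rm(EHI)} in Theorem \ref{thm:levy}]
Let $u\ge0$ be harmonic in $B_{2R}$. If $G=0$, apply (b) to $u_\varrho$ with the radius $R-\varrho$, and let $\varrho\to0$.

If $G>0$, then $\theta(\ell)\to1$ as $\ell\to0$. So for small $\ell$, an interval $[s,r]$ with $r=R/(20n)$ on which the function $\theta$ of $\nu_\ell$ is at most $1/N$ lies to the right of $\ell$. Hence $\nu_\ell$ satisfies case (1) or case (2) of Proposition \ref{prop:harnack} at scale $r$, with constants independent of $\ell$. Apply the proposition to $u_\varrho$ around the points of $B_R$, pass to the limit, and use a chain of balls.
\end{proof}

\subsection{Necessity}
The next proposition completes the proofs of Theorems \ref{thm:main} and \ref{thm:levy}.

\begin{prop}
If $X$ satisfies {\rm(EHI)} on $(0,R_0)$ with constant $C_H$, then {\rm(H)} holds on $(0,R_0)$ with $N=N(n,C_H)$.
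\end{prop}

\begin{proof}
In this proof, constants depend only on $n$ and $C_H$. Let $\epsilon\in(0,\epsilon_0]$ be a small constant, to be fixed in Steps 1 and 2. Take $R<R_0$ with $\vartheta:=\theta(R)\le\epsilon$. By scaling, we may assume $R=1<R_0$ and $h(1)=1$. By Lemma \ref{lem:h} and \eqref{exit},
\begin{equation}\label{small}
\nu(1)\le C\vartheta,\qquad\E_x\tau_D\le2\quad\text{if }D\subset B_{100}.
\end{equation}

\smallskip
\emph{Step 1. We show that}
\begin{equation}\label{step1}
\nu(1)\le C\nu(47),\qquad\text{and}\qquad\nu(1)\ge c(\epsilon)>0\ \text{ if }\vartheta=\epsilon .
\end{equation}
Let $D=B_{100}\setminus\ol B_1$ and $u(x)=\Prob_x(X_{\tau_D}\in\ol B_1)$. This function is radial and harmonic in $D$. It takes values in $[0,1]$, equals $1$ on $\ol B_1$, and vanishes outside $B_{100}$. Put $a=u(2e_1)$. Applying (EHI) along a chain of balls of radius $1/20$ on the $e_1$ axis, we get
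\begin{equation}\label{chain}
C^{-1}a\le u(x)\le Ca\quad\text{for }11/10\le|x|\le60 .
\end{equation}
Apply Lemma \ref{lem:jump} with $x_0=\frac{13}{10}e_1$ and $r=\frac1{10}$. Keeping only the integral over $B_1\cap B_{4/5}(x_0)$, we obtain
\begin{equation}\label{lower}
\nu(1)\le Ca .
\end{equation}
For $x\in D':=B_{100}\setminus\ol B_3$, the strong Markov property, \eqref{IWb} and \eqref{small} give
\[
u(x)\le\sup_{2\le|z|\le3}u(z)+\Prob_x(X_{\tau_{D'}}\in B_2)\le Ca+2|B_2|\nu(1).
\]
By \eqref{chain} and \eqref{lower}, it follows that $u\le Ca$ everywhere outside $B_2$.

Now apply Lemma \ref{lem:up} with $x_0=50e_1$ and $r=1$. For $x\in\ol B_1(x_0)$, we split the tail according to whether $x+y$ lies in $B_2$:
\[
\Tail(u;x,1)\le|B_2|\nu(47)+|B_{100}|\nu(1)\,Ca .
\]
With \eqref{small} and \eqref{chain}, this gives $a\le C\vartheta a+C\nu(47)$. If $\epsilon$ is small, we conclude that
\begin{equation}\label{upper}
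a\le C\nu(47).
\end{equation}
Together with \eqref{lower}, this proves the first part of \eqref{step1}.

If $\vartheta=\epsilon$, let $\Phi=e^{-p|x|^2}$ be the barrier of Lemma \ref{lem:bar} for this $\epsilon$. Since $L\Phi\ge0$ in $D$, Dynkin's formula gives
\[
e^{-4p}=\Phi(2e_1)\le\E_{2e_1}\Phi(X_{\tau_D})\le a+e^{-10^4p}.
\]
So $a\ge c(\epsilon)>0$. The second part of \eqref{step1} follows from \eqref{upper} and $\nu(47)\le\nu(1)$.

\smallskip
\emph{Step 2. We show that there is $A_2\ge2$ such that}
\begin{equation}\label{step2}
\nu(r)\le A_2\nu(r+7)\quad\text{for all }r\ge1 .
\end{equation}
Let $r\ge9$. This time put $D=B_{20}$, $E=B_1((r+14)e_1)$ and $u(x)=\Prob_x(X_{\tau_D}\in E)$. By \eqref{IWb} and \eqref{small},
\[
\sup_Du\le C\nu(r-7).
\]
Lemma \ref{lem:jump} with center $17e_1$ and radius $1$ gives $\nu(r)\le Cu(17e_1)$. By (EHI) and a chain of balls, $u(17e_1)\le Cu(-17e_1)$. Lemma \ref{lem:up} with center $-17e_1$ and radius $1$ gives
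\[
u(-17e_1)\le C\big(\vartheta+\nu(1)\big)\sup_Du+C\nu(r+29).
\]
Combining these estimates with \eqref{small}, we obtain
\begin{equation}\label{rec}
\nu(r)\le C_3\nu(r+7)+C_3\vartheta\,\nu(r-7)\quad\text{for }r\ge9 .
\end{equation}
By Step 1, we can fix $A_2\ge\max\{2,2C_3\}$, independently of $\epsilon$, so that \eqref{step2} holds for $1\le r\le9$. We now fix $\epsilon$ so that also $C_3A_2\epsilon\le1/2$. If $r\ge9$ and \eqref{step2} holds at $r-7$, the last term of \eqref{rec} is at most $\nu(r)/2$. Then \eqref{step2} holds at $r$. By induction it holds for all $r\ge1$.

Returning to the original scale, we have proved the following for every $s<R_0$:
\begin{equation}\label{sofar}
\begin{aligned}
\theta(s)\le\epsilon&\ \Longrightarrow\ \nu(r)\le A_2\nu(r+s)\ \text{ for all }r\ge s,\\
\theta(s)=\epsilon&\ \Longrightarrow\ s^n\nu(s)\ge c\,h(s).
\end{aligned}
\end{equation}

\smallskip
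\emph{Step 3. We prove \eqref{H2}.} We keep the normalization $R=h(1)=1$. Let $t$ be the smallest number in $[\vartheta,1]$ such that $\theta\le\epsilon$ on $[t,1]$. Put $q=\log_2A_2$. By the first line of \eqref{sofar}, $\nu(s)\le A_2\nu(2s)$ on $[t,1]$. Hence
\[
\nu(t)\le A_2t^{-q}\nu(1)\le A_2\vartheta^{-q}\nu(1).
\]
If $t>\vartheta$, then $\theta(t)=\epsilon$ by continuity, and the second line of \eqref{sofar} gives $\nu(t)\ge c$.

If $t=\vartheta$, we use $\theta(t)\le1/2$ to get $K(t)\le T(t)\le1+|B_1|\nu(t)$. Then
\[
\vartheta=K(1)\le t^2K(t)+|B_1|\nu(t)\le\vartheta^2+2|B_1|\nu(t),
\]
so $\nu(t)\ge\vartheta/(4|B_1|)$.

In both cases $\nu(1)\ge c\,\vartheta^{q+1}$. Finally, choose $N\ge\max\{A_2,1/\epsilon\}$ so large that $c\,\vartheta^{q+1}\ge\vartheta^N$ for all $\vartheta\le1/N$. Then \eqref{H1} and \eqref{H2} hold whenever $R<R_0$ and $\theta(R)\le1/N$.
\end{proof}

\end{document}
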